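\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Her}{\mathcal{H}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\pole}{\mathbf{n}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\begin{document}

\title{\textbf{\Large The quantized blow-up rates for the planar
harmonic map heat flow without symmetry}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study finite-time singularities of the harmonic map heat flow from a planar
domain to the two-sphere at which one quantum of energy is lost. We prove that,
unless the bubble shrinks faster than every power of $T-t$, its size is
asymptotic to $\kappa\,(T-t)^k|\log(T-t)|^{-2k/(2k-1)}$ for an integer $k\ge1$,
and the rescaled solution has a unique limit. In all cases the gradient is at
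least of order $|\log(T-t)|^2/(T-t)$, which is optimal.

The antiholomorphic derivative of the map solves a magnetic heat equation whose
field concentrates at a point. We analyse it in self-similar variables, with a
Hardy inequality controlling the core of the bubble.

These rates were predicted by van den Berg, Hulshof and King for corotational
maps and are known to be attained by specially constructed solutions. Here the
solution need have no symmetry and the data are not prepared.
\end{abstract}

\section{Introduction}

This paper is about the speed at which a bubble can collapse in the harmonic map
heat flow
\begin{equation}\label{flow}
  u_t=\Delta u+|\nabla u|^2u, \qquad u:\Omega\times[0,T)\to S^2\subset\Real^3 .
\end{equation}
Here $\Omega\subset\Real^2$ is open, $T<\infty$, the map $u$ is smooth, and its
energy $\int_\Omega|\nabla u|^2$ is bounded in time. No boundary condition is
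imposed.

By Struwe's theory~\cite{St}, $u$ extends smoothly to $t=T$ away from finitely
many points. The measures $|\nabla u|^2dx$ converge to $|\nabla u(T)|^2dx$ plus
an atom of mass at least $8\pi$ at each of these points. We call a singular
point \emph{simple} if the mass equals $8\pi$. For instance, every singularity
of an energy-decreasing flow with initial energy below $16\pi$ is simple. The
number $8\pi$ is the energy of the bubble
$$
  Q(x):=\Pi(1/z), \qquad
  \Pi(W):=\frac{(2\,\Re W,\;2\,\Im W,\;1-|W|^2)}{1+|W|^2}, \qquad z=x_1+ix_2,
$$
for which $\max|\nabla Q|=\sqrt8$. Given a singular point $x_0$, we fix a closed
disc $\overline{B_\rho(x_0)}\subset\Omega$ containing no other one and define the
\emph{blow-up scale}
$$
  \lambda_0(t):=\sqrt8\,\big/\,\|\nabla u(t)\|_{L^\infty(B_\rho(x_0))}.
$$

\begin{Theorem}\label{Thm}
At a simple singular point $x_0$, one of the following holds as $t\to T$.
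\begin{enumerate}
\item[\rm(i)] There are an integer $k\ge1$, a number $\kappa>0$ and a matrix
$O\in O(3)$ such that
\begin{equation}\label{rates}
  \lambda_0(t)=\big(\kappa+o(1)\big)\,
  \frac{(T-t)^k}{|\log(T-t)|^{\frac{2k}{2k-1}}}
\end{equation}
and $u(x_0+\lambda_0(t)\,\cdot\,,t)\to OQ$ in $C^\infty_{\rm loc}(\Real^2)$.
\item[\rm(ii)] $\lambda_0(t)\le C_m(T-t)^m$ for every $m$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{Cor}
At every simple singular point, $\lambda_0(t)\,|\log(T-t)|^2/(T-t)$ has a finite
limit. In particular, for some $c>0$ and all $t$ close to $T$,
$$
  \|\nabla u(t)\|_{L^\infty(B_\rho(x_0))}\ge c\,\frac{|\log(T-t)|^2}{T-t}.
$$
\end{Corollary}

Every value of $k$ occurs~\cite{RS2}. Thus \eqref{rates} is exactly the list of
rates of finite order, and the corollary is sharp. We do not exclude
alternative~(ii), of which we know no example.

\subsection{Relation to magnetic Hardy inequalities}

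We take our strategy from Krej\v{c}i\v{r}\'ik's work~\cite{K} on the linear heat
equation with a compactly supported magnetic field. In self-similar variables and
a Gaussian-weighted space (cf.~\cite{EK}), the generator of that equation is a
harmonic oscillator perturbed by a field that shrinks to a point. A Hardy
inequality~\cite{LW}, rescaled together with the field, controls the solution
near the point. Only the total flux survives in the limit, so symmetry of the
field plays no role.

An equation of this type is hidden in~\eqref{flow}. Put
\begin{equation}\label{Psi}
  \Psi:=\partial_1u+u\times\partial_2u, \qquad
  J:=u\cdot(\partial_1u\times\partial_2u).
\end{equation}
The field $\Psi$ is tangent to the sphere and satisfies
\begin{equation}\label{magnetic}
  D_t\Psi=(D_1^2+D_2^2)\Psi-J\Psi ,
\end{equation}
where $D$ is the covariant derivative. In a moving frame, this is the heat
equation of a Pauli operator with magnetic field $J$. At a simple singularity,
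$J$ concentrates two flux quanta at a point. For integer flux the limiting
oscillator in~\cite{K} is the free one, and its radial eigenvalues $0,1,2,\dots$
account for the powers in~\eqref{rates}. The logarithms come from the next-order
effect of the Hardy inequality; for the linear problem, such an effect is
anticipated in the last section of~\cite{K}. The new difficulty is that the speed
at which the field shrinks is itself the unknown.

\subsection{Relation to previous results}

Chang, Ding and Ye~\cite{CDY} showed that corotational solutions can blow up in
finite time. Van den Berg, Hulshof and King~\cite{BHK} derived \eqref{rates} in
that class by formal asymptotics. Rapha\"el and Schweyer constructed corotational
solutions with $k=1$ in~\cite{RS1} and with arbitrary $k$ in~\cite{RS2}.
D\'avila, del Pino and Wei~\cite{DPW} constructed non-symmetric solutions with
$k=1$.

Much less is known about an arbitrary solution. Angenent, Hulshof and
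Matano~\cite{AHM} proved that the scale is $o(T-t)$ for corotational flows on the
disc. For general targets, Topping~\cite{To} improved the self-similar bound by a
logarithm along a sequence of times, and showed that bubbles need not be unique.
Jendrej, Lawrie and Schlag~\cite{JLS} obtained a bubble decomposition that is
continuous in time but gives no rates. Kim and Merle~\cite{KM} classified the
equivariant dynamics of index at least three, where no finite-time blow-up
occurs.

The closest work in technique is that of Song and Waldron~\cite{SW}. For almost
holomorphic flows they bound $\Psi$, deduce a power bound on the scale, and prove
that there are no necks. Our Proposition~\ref{Prop.bubble} is largely a local
form of their results. Equations like~\eqref{magnetic} also underlie the
equivariant analysis in~\cite{GGT}. Hermite expansions at a blow-up point go back
to~\cite{FK}, among others. An oscillator with a small hole governs the radial
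Stefan problem as well; see \cite{HR} for constructions and \cite{KW} for a
recent classification. We know of no earlier result that determines the rate for
arbitrary non-symmetric solutions of~\eqref{flow}.

\subsection{The idea of the proof}

\textbf{I (removing the smooth part).}
Without symmetry, the Taylor expansion of $u$ may contain terms that are much
larger than the tail of the bubble and yet do not drive the collapse. We collect
them in a smooth background, chosen to approximate $u$ to the highest possible
order.
\smallskip\\
\textbf{II (passing to self-similar variables).}
Viewed in $\Real^3$, the field $\Psi$ solves the free heat equation up to a normal
force and a lower-order term. Hence it almost satisfies the energy inequality of
the free oscillator. The magnetic field is now encoded in the constraint
$\Psi\cdot u=0$, which yields a Hardy inequality at the scale of the bubble.
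\smallskip\\
\textbf{III (testing with a logarithm).}
We test the equation with Hermite polynomials and with $\log|y|$. The Hardy
inequality bounds the contribution of the core, so no approximate solution has to
be built there.
\smallskip\\
\textbf{IV (solving the reduced problem).}
A better background can be found unless a radial eigenfunction dominates. In that
case its amplitude obeys an ordinary differential equation, which
gives~\eqref{rates}.

\subsection{The content of the paper}

Section~\ref{Sec.pre} contains the equation for $\Psi$, a first description of
the bubble and the Hardy inequality. Steps I--IV occupy Section~\ref{Sec.ss},
whose central result is Proposition~\ref{Prop.reduced}. Some remaining questions
are listed in Section~\ref{Sec.end}.

\section{Preliminaries}\label{Sec.pre}

We translate $(x_0,T)$ to $(0,0)$. All statements concern times $t<0$ close to
zero, and constants may depend on $u$. We identify $\Com$ with $\Real^2$ and with
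the horizontal plane in $\Real^3$, and write $\pole:=\Pi(0)=(0,0,1)$.

The tangent plane at $u$ is a complex line, with $i$ acting as $u\times$. The
operators $D_j$, $D_t$ are the tangential parts of $\partial_j$, $\partial_t$.
The differential $d\Pi$ is complex-linear and $d\Pi_0=2\,\mathrm{id}$. Wherever
$u=\Pi(W)$, we have
\begin{equation}\label{stereo}
  \Psi=2\,d\Pi_W(W_{\bar z}), \qquad
  W_t=\Delta W-\Gamma(W)W_zW_{\bar z}, \qquad
  \Gamma(W):=\frac{8\overline W}{1+|W|^2}.
\end{equation}

\begin{Proposition}\label{Prop.eq}
We have $|\Psi|^2=|\nabla u|^2-2J$ and $u_t=(D_1-iD_2)\Psi$. Moreover, $\Psi$
solves~\eqref{magnetic} and
\begin{equation}\label{extrinsic}
  \Psi_t-\Delta\Psi=2\,(\nabla\Psi:\nabla u)\,u+|\Psi|^2\,\partial_1u .
\end{equation}
\end{Proposition}
\begin{proof}
The first identity follows by expanding the square, and the second from
$D_1\partial_2u=D_2\partial_1u$. Since $D_t\Psi=(D_1+iD_2)u_t$ and
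$[D_1,D_2]=-iJ$, we get~\eqref{magnetic}.

The normal part of~\eqref{extrinsic} results from applying $\partial_t-\Delta$ to
$\Psi\cdot u=0$. Since $D_j\Psi=\partial_j\Psi+(\Psi\cdot\partial_ju)u$, the
tangential part of $\Psi_t-\Delta\Psi$ is
$\sum_j(\Psi\cdot\partial_ju)\partial_ju-J\Psi$. Represent $\partial_ju$ by
$b_j\in\Com$ in an orthonormal frame, so that $\Psi=b_1+ib_2$. Then this part
equals
$$
  \big(\tfrac12|\nabla u|^2-J\big)\Psi+\tfrac12\overline\Psi\,(b_1^2+b_2^2)
  =\tfrac12|\Psi|^2(\Psi+b_1-ib_2)=|\Psi|^2b_1 . \qedhere
$$
\end{proof}

\begin{Proposition}\label{Prop.bubble}
After composing $u$ with an element of $O(3)$, there are $\rho_0>0$ and $C^1$
functions $\lambda(t)>0$, $\xi(t)\in\Real^2$, both tending to zero, with the
following properties on $B_{2\rho_0}$. Here $d:=\lambda+|x-\xi|$.
\begin{enumerate}
\item[\rm(a)] Every sequence of times tending to $0$ has a subsequence along
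which $u(\xi+\lambda\,\cdot)\to\Pi(c/z)$ in $C^\infty_{\rm loc}$, with $|c|=1$.
Outside $B_{2\lambda}(\xi)$ we have $u=\Pi(W)$ with $|W|\le1$, and $W\to0$ as
$(x,t,\lambda/d)\to0$.
\item[\rm(b)] $|\Psi|\le C$ and
$|\dot\lambda|+|\dot\xi|\le C\|\nabla\Psi\|_{L^2(B_{2\lambda}(\xi))}\le C$.
\item[\rm(c)] $|\nabla u|\le C/d$ and $|\nabla u|\le C\lambda/d^2+g$, where
$g(t)$ is bounded in $L^q(B_{2\rho_0})$ for every $q<\infty$.
\end{enumerate}
In particular, $\lambda_0/\lambda\to1$ and $\lambda+|\xi|\le C|t|$.
\end{Proposition}
\begin{proof}
\emph{Step 1: the bubble.} We use the local energy identity
\begin{equation}\label{local}
  \frac{d}{dt}\int\varphi\,|\nabla u|^2
  =-2\int\varphi\,|u_t|^2-2\sum_j\int\partial_j\varphi\;u_t\cdot\partial_ju ,
  \qquad \varphi\in C_0^\infty(\Omega).
\end{equation}
It shows that $u_t$ is locally square integrable up to $t=0$. It follows that the
energy localized at scale $\rho$ changes by $o(1)$ over a time interval of length
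$\rho^2$, uniformly as $\rho\to0$. The small-energy regularity
theorem~\cite{St,St2} can therefore be used with smallness at a single time:
there is $\theta_0\in(0,8\pi)$ such that, for $\theta\le\theta_0$ and
$\rho\le\rho(\theta)$,
\begin{equation}\label{regularity}
  \int_{B_\rho(x)}|\nabla u(t)|^2\le\theta
  \ \Longrightarrow\
  \rho^m|\nabla^mu|\le C_m\sqrt\theta
  \ \text{ on } B_{\rho/4}(x)\times[t-\tfrac{\rho^2}{16},t]
\end{equation}
for all $m\ge1$.

Let $\ell(t)$ be the least radius of a disc $B_\ell(x_t)$ carrying energy
$\theta_0$, with centre in a fixed small closed neighbourhood of $0$. Then
$\ell\to0$ and $x_t\to0$. By~\eqref{regularity}, the parabolic rescalings of $u$
at $(x_t,t)$ with scale $\ell$ subconverge smoothly along any sequence $t\to0$.
The limit is non-constant, independent of time, and of energy at most $8\pi$.

A harmonic map $\Real^2\to S^2$ of finite energy is a rational function of $z$ or
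of $\bar z$, and its energy is $8\pi$ times the degree~\cite{SU,EW}. So the limit
is a M\"obius map or the conjugate of one, and it exhausts the atom. Hence the
energy in the neck $\{\Lambda\ell\le|x-x_t|\le\rho\}$ tends to zero as
$(t,\rho,1/\Lambda)\to0$. By~\eqref{regularity}, so does the supremum of
$|x-x_t||\nabla u|$ on the neck.

\emph{Step 2: the bound on $\Psi$.} For small fixed $\rho$, the continuous
function $t\mapsto\int_{B_\rho}J$ stays close to $\{\pm4\pi\}$. After a
reflection of the target, all limits are therefore holomorphic. Consequently
$\int_{B_\rho}|\Psi|^2\to0$ as $(t,\rho)\to0$.

By~\eqref{magnetic}, $q:=|\Psi|^2$ satisfies $q_t-\Delta q\le-2Jq\le q^2$. Suppose
that $q$ is unbounded near $(0,0)$. Rescaling at a weighted maximum, as
in~\cite{St2}, gives functions on the unit backward cylinder with $0\le q\le4$,
$q(0,0)=1$, $q_t-\Delta q\le4q$ and arbitrarily small integral. This contradicts
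the mean value inequality, so $\Psi$ is bounded. The interior gradient estimate
for~\eqref{extrinsic} at scale $\ell$ then gives $|\nabla\Psi|\le C/\ell$.

\emph{Step 3: the parameters.} In polar coordinates $(\varrho,\vartheta)$ about
$x_t$ we have $|u_\varrho+\varrho^{-1}u\times u_\vartheta|=|\Psi|$. Let
$\bar u(\varrho)$ be the circular mean of $u$. The functions
$u\times u_\vartheta$ and $(u-\bar u)\times u_\vartheta$ have the same mean, so
Wirtinger's inequality gives
$$
  |\bar u_\varrho|\le\frac C\varrho\int_0^{2\pi}|u_\vartheta|^2\,d\vartheta+C .
$$
By Step~1, the oscillation of $u$ on the neck tends to zero. Thus $u(\cdot,0)$
has a limit at the origin, which we rotate to $\pole$. All the limits in Step~1
then have the form $\Pi(c/(z-z_0))$ with $c\ne0$.

Choose $\rho_0$ and $\Lambda$ so that the preceding bounds hold on $B_{3\rho_0}$
and the third component satisfies $u_3>0$ on
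$B_{3\rho_0}\setminus B_{\Lambda\ell}(x_t)$. Take a smooth $\omega\ge0$ vanishing
on $[0,1]$ with $\int_{\Real^2}\omega(Q_3)=1$, and set
$$
  \lambda^2:=\int_{B_{3\rho_0}}\omega(u_3)\,dx, \qquad
  \xi:=\lambda^{-2}\int_{B_{3\rho_0}}x\,\omega(u_3)\,dx .
$$
For the map $\Pi(c/(z-z_0))$, the same integrals over $\Real^2$ return $|c|$ and
$z_0$. Hence $\lambda$ is comparable to $\ell$ and $|\xi-x_t|\le C\ell$. We
obtain (a) and the first bound in~(c). Differentiation gives
$|\dot\lambda|+|\dot\xi|\le C\lambda^{-1}\int_{B_{2\lambda}(\xi)}|u_t|$. Since
$|u_t|\le\sqrt2|\nabla\Psi|$, this proves~(b).

\emph{Step 4: the gradient.} Here and below,
\begin{equation}\label{eta}
  \eta:=\eta_0(|x-\xi|/\lambda),
\end{equation}
where $0\le\eta_0\le1$ is smooth, vanishes on $[0,2]$ and equals $1$ on
$[3,\infty)$. Cut off $\eta W$ between the radii $2\rho_0$ and $3\rho_0$. The
$\bar z$-derivative of the result is the sum of a bounded, compactly supported
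function and $W\eta_{\bar z}$. The $z$-derivative is the Beurling transform of
this sum. The first term contributes a function bounded in $L^q$,
$1<q<\infty$. The second has $L^1$-norm $O(\lambda)$, so it contributes
$O(\lambda/d^2)$ outside $B_{4\lambda}(\xi)$. Inside that disc,
$|\nabla u|\le C/\lambda$.
\end{proof}

\begin{Proposition}[Hardy inequality]\label{Prop.Hardy}
For $\lambda\le\rho\le\rho_0$,
\begin{equation}\label{Hardy}
  \int_{B_\rho(\xi)}\frac{\lambda}{d^3}\,|\Psi|^2\,dx
  \le C\int_{B_\rho(\xi)}|\nabla\Psi|^2\,dx .
\end{equation}
\end{Proposition}
\begin{proof}
We have $u\cdot\partial_j\Psi=-\Psi\cdot\partial_ju$. On $B_\lambda(\xi)$, the
map $\lambda\,du$ is a uniformly invertible map onto the tangent plane, by
Proposition~\ref{Prop.bubble}(a). Hence $|\Psi|\le C\lambda|\nabla\Psi|$ there.
Apply the Poincar\'e inequality on successively doubled discs. For
$\lambda\le\varrho\le\rho$, it bounds the mean of $|\Psi|^2$ over
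$B_\varrho(\xi)$ by
$C(1+\log(\varrho/\lambda))^2\int_{B_\rho(\xi)}|\nabla\Psi|^2$. Multiply by
$\lambda/\varrho$ and sum over dyadic $\varrho$.
\end{proof}

\section{The self-similarity transformation}\label{Sec.ss}

We introduce
$$
  r:=\sqrt{-t}=e^{-s/2}, \qquad y:=\frac{x-\xi(t)}{r}, \qquad
  \eps:=\frac\lambda r\le Cr, \qquad L:=\log\frac1\eps\ge\frac s2-C .
$$
Functions keep their names in the variables $(y,s)$. The symbols $\nabla$,
$\partial_z$, $\partial_{\bar z}$ still refer to $x$, and a dot to $t$. Then
$$
  r^2(\partial_t-\Delta)=\partial_s+H-r\,\dot\xi\cdot\nabla_y, \qquad
  H:=-\Delta_y+\tfrac12\,y\cdot\nabla_y .
$$

Let $\gamma(y):=(4\pi)^{-1}e^{-|y|^2/4}$. We write $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$ for the norm and the pairing of $L^2(\gamma\,dy)$.
Further, $\|f\|_1^2:=\|f\|^2+\|\nabla_yf\|^2$, and $\|\cdot\|_{-1}$ is the dual
norm. The operator $H$ is unitarily equivalent to a shifted harmonic oscillator.
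Its eigenvalues are $n/2$, $n=0,1,\dots$, and the eigenspace $\Her_n$ is spanned
by the Hermite polynomials of degree $n$. We put $\Her_\alpha:=\{0\}$ for
non-integer $\alpha$.

Recall that $\|f\|_1$ controls $\|yf\|$ and $\|f\gamma^{1/2}\|_{L^q(dy)}$ for
$2\le q<\infty$. By Proposition~\ref{Prop.bubble}(c), $\nabla_yu$ has norm
$O(r^{1/2})$ in $L^{4/3}(dy)+L^4(dy)$. Thus
\begin{equation}\label{multiplier}
  \int_{\{|x|<2\rho_0\}}|\nabla_yu|\,|f_1|\,|f_2|\,\gamma\,dy
  \le Cr^{1/2}\|f_1\|_1\|f_2\|_1 .
\end{equation}

For a function $F$ of $s$ we use the notation
$$
  [F](s):=\Big(\int_s^{s+1}|F|^2\Big)^{1/2}, \qquad
  F\preceq r^\beta \iff F=O(r^{\beta-\nu})\ \text{ for all }\nu>0 .
$$

\subsection{An equivalent problem relative to a background}

A \emph{background} is a function $V\in C_0^\infty(\Real^2\times\Real;\Com)$ with
$|V|\le1$ and $V(0,0)=0$ such that
\begin{itemize}
\item $V$ solves the evolution equation in~\eqref{stereo} to infinite order at
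$(0,0)$;
\item $V_{\bar z}(0,t)$ vanishes to infinite order at $t=0$.
\end{itemize}
An example is $V=0$. In Taylor expansions, $t$ has degree two.

\begin{Proposition}\label{Prop.Borel}
Let $V$ be a background and $h$ a homogeneous caloric polynomial of degree
$n\ge1$ with $h_{\bar z}(0,t)\equiv0$. Then some background agrees with $V+h$ up
to terms of degree at least $n+1$.
\end{Proposition}
\begin{proof}
We construct the homogeneous terms $V'_m$, $m>n$, recursively. The nonlinearity
is at least cubic, so the equation prescribes $(\partial_t-\Delta)V'_m$ in terms
of lower-degree terms. A homogeneous polynomial solution exists. If $m$ is even,
$\partial_{\bar z}V'_m(0,t)=0$ automatically. If $m$ is odd, we arrange this by
adding a multiple of the caloric extension of $\bar z|z|^{m-1}$. Borel's lemma
and a cut-off finish the proof.
\end{proof}

Fix a background, on which constants may now depend. Let $U:=\Pi(V)$ and
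$P:=\partial_1U+U\times\partial_2U$. Then
\begin{equation}\label{P}
  |P|\le C|x|+C_mr^m \quad\text{for all } m .
\end{equation}
With $\eta$ from~\eqref{eta}, define
\begin{gather*}
  v:=u-U, \qquad \Phi:=\Psi-P, \qquad R:=|P||\nabla v|+|v|,\\
  w:=\eta\,(W-V), \qquad \phi:=\eta\,(W-V)_{\bar z}, \qquad
  \sigma:=(W-V)\,\eta_{\bar z}.
\end{gather*}
Thus $w_{\bar z}=\phi+\sigma$. Since $|v|\le2$, we also have
$|P||v||\nabla u|\le CR$.

We extend these functions to $\Real^2$ by a fixed cut-off equal to $1$ on
$B_{\rho_0}$ and supported in $B_{2\rho_0}$. The errors caused by the cut-off,
and by $V$ being only a formal solution, are $O((|x|+r)^m)$ for all $m$. They
contribute $O(r^m)$, for all $m$, to each Gaussian integral below, and we omit
them.

The function $\sigma$ is supported in $2\eps\le|y|\le3\eps$ and is
$O(1/\lambda)$. Put
$$
  a:=\frac1\pi\int\sigma\,dx, \qquad
  A:=\frac{a}{4r^2}=\gamma(0)\int\sigma\,dy .
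$$
By Proposition~\ref{Prop.bubble}(a),
\begin{equation}\label{a}
  |a|/\lambda\to1, \qquad
  u(\xi+\lambda\,\cdot)-\Pi\Big(\frac{a}{|a|\,z}\Big)\to0
  \ \text{ in } C^\infty_{\rm loc}.
\end{equation}

\begin{Proposition}\label{Prop.basic}
We have
\begin{equation}\label{energy}
  \frac12\frac{d}{ds}\|\Phi\|^2+\|\nabla_y\Phi\|^2
  \le Cr\big(\|\Phi\|_1^2+\|R\|^2\big).
\end{equation}
Moreover, $w_t=4\phi_z+G$, where $G=0$ on $B_{2\lambda}(\xi)$ and
\begin{gather}
  |G|\le C\big(|\dot\lambda|+|\dot\xi|\big)\lambda^{-1}
  \mathbf 1_{B_{3\lambda}(\xi)}+C|\nabla u||\Phi|+CR, \label{G}\\
  \|G\|_{-1}\le Cr^{-1/2}\big(\|\Phi\|_1+\lambda\big)+C\|R\|. \label{Gnorm}
\end{gather}
\end{Proposition}
\begin{proof}
Subtracting the equations~\eqref{extrinsic} for $\Psi$ and $P$ gives
\begin{align*}
  \Phi_t-\Delta\Phi={}&2\,(\nabla\Phi:\nabla u+\nabla P:\nabla v)\,u
  +2\,(\nabla P:\nabla U)\,v\\
  &+(|\Psi|^2-|P|^2)\,\partial_1u+|P|^2\partial_1v .
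\end{align*}
Since $u\cdot\Phi=-P\cdot v$ and $\Psi$ is bounded,
$$
  \Phi\cdot(\Phi_t-\Delta\Phi)
  \le C\big(R|\nabla\Phi|+R^2+R|\Phi|+|\nabla u||\Phi|^2\big).
$$
Multiply by $r^2\gamma$ and integrate in $y$. Using \eqref{multiplier} and
$|\dot\xi|\le C$, we obtain~\eqref{energy}.

Next, \eqref{stereo} gives
$$
  G=\eta_t(W-V)-\big(4\eta_z+\eta\,\Gamma(W)W_z\big)(W-V)_{\bar z}
  -\eta\,V_{\bar z}\big(\Gamma(W)W_z-\Gamma(V)V_z\big)
$$
and, outside $B_{2\lambda}(\xi)$,
\begin{equation}\label{Phiphi}
  \Phi=2\,d\Pi_W\big((W-V)_{\bar z}\big)+2\,(d\Pi_W-d\Pi_V)(V_{\bar z}).
\end{equation}
Hence $|(W-V)_{\bar z}|\le C(|\Phi|+|P||v|)$ there. Also
$\lambda^{-1}\le C|\nabla u|$ on $B_{3\lambda}(\xi)$, and \eqref{G} follows.
Finally, Proposition~\ref{Prop.bubble}(b) implies
\begin{equation}\label{speed}
  |\dot\lambda|+|\dot\xi|\le C\big(\|\Phi\|_1+\lambda\big).
\end{equation}
Together with \eqref{G} and~\eqref{multiplier}, this gives~\eqref{Gnorm}.
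\end{proof}

\begin{Proposition}\label{Prop.outer}
Let $\beta>0$, $\eps\preceq r^\beta$ and
$\big[\,r\|w\|+r^2\|G\|_{-1}\big]\preceq r^\beta$. Then there are
$h_n\in\Her_n$, independent of $s$, with
$\|w-\sum_{n<\beta}r^nh_n\|\preceq r^\beta$.
\end{Proposition}
\begin{proof}
We apply Duhamel's formula on $[s,s+1]$ to
$$
  w_s+Hw=r\,\dot\xi\cdot\nabla_yw+r^2G-4r^2\sigma_z .
$$
The first two terms are handled by the energy estimate for $H$, since
$\|\nabla_yw\|_{-1}\le C\|w\|$. The last is a $y$-derivative of $4r\sigma$, whose
$L^p(dy)$-norm is $O(\eps^{2/p-1})$. For $1<p<2$ and $0<\tau\le1$, the
Gagliardo--Nirenberg inequality gives
$\|e^{-\tau H}\chi\|_{W^{1,p'}(B_1)}\le C_p\tau^{-1/p}\|\chi\|$, which is
integrable in $\tau$. By duality, with $p$ close to $1$,
$$
  \sup_{0\le\tau\le1}\|w(s+\tau)-e^{-\tau H}w(s)\|\preceq r^\beta .
$$
For $n<\beta$, the $\Her_n$-component of $r^{-n}w$ therefore converges to some
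$h_n$, with error $\preceq r^{\beta-n}$. On the sum of the other eigenspaces
$\|e^{-H}\|\le e^{-\beta/2}$, and we iterate the last estimate.
\end{proof}

\subsection{The best background}

We say that $V$ has \emph{order} $\alpha\ge0$ if
$$
  \|w\|\preceq r^{\alpha+1} \qquad\text{and}\qquad
  \|\Phi\|+\big[\|\Phi\|_1\big]\preceq r^\alpha .
$$

\begin{Proposition}\label{Prop.order}
The background $V=0$ has order $0$. If the supremum of the orders of all
backgrounds is finite, it is attained. If $V$ has order $\alpha$, then
\begin{equation}\label{sizes}
  \lambda+|\xi|\preceq r^{\alpha+2}, \qquad
  \|v\|+\big[\|R\|\big]\preceq r^{\alpha+1}, \qquad
  \big[\|G\|_{-1}\big]\preceq r^{\alpha-1/2},
\end{equation}
and, for each fixed real $\chi\in L^4(\gamma\,dy)$,
\begin{equation}\label{compare}
  |\langle\Phi-4\phi,\chi\rangle|\preceq r^{\alpha+1/2}.
\end{equation}
\end{Proposition}
\begin{proof}
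For $V=0$, the functions $\Phi=\Psi$, $R$ and $w$ are bounded. So \eqref{energy}
gives $[\|\Psi\|_1]\le C$. By~\eqref{Gnorm}, Proposition~\ref{Prop.outer} applies
with $\beta=1$. The constant $h_0$ vanishes, because $\|w\|\to0$ by
Proposition~\ref{Prop.bubble}(a). Thus $V=0$ has order $0$.

Let the supremum lie in $(j,j+1]$, with $j\ge0$ an integer, and let $V$, $V'$
have orders greater than $j$. Then $\|\eta(V-V')\|=o(r^{j+1})$, so their Taylor
series agree up to degree $j+1$. Hence $\|V-V'\|=O(r^{j+2})$ and
$\|P-P'\|_1=O(r^{j+1})$. It follows that $V$ has every order that $V'$ has. By
the definition of $\preceq$, the supremum is an order of $V$.

Now let $V$ have order $\alpha$. Integrate \eqref{speed} from $t$ to $0$ and
absorb the term $C|t|\sup_{[t,0)}\lambda$. This gives the first bound
in~\eqref{sizes}, and then $\|v\|\le C\|w\|+C\eps\preceq r^{\alpha+1}$. Since $v$
is bounded, splitting the integral at $|y|=s$ gives $\|yv\|\preceq r^{\alpha+1}$
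as well.

Because $|u|=|U|=1$, we have
$v\cdot(v_t-\Delta v)=\frac12|v|^2(|\nabla u|^2+|\nabla U|^2)$. Multiply by
$r^2|y|^2\gamma$, integrate, and use $|y||\nabla_yu|\le C$. We get
$$
  \frac{d}{ds}\|yv\|^2+\big\||y|\nabla_yv\big\|^2\le C\|(1+|y|)v\|^2 ,
$$
so $[\||y|\nabla_yv\|]\preceq r^{\alpha+1}$. By \eqref{P} and the bound on the
energy,
$$
  \|R\|\le C\big\||y|\nabla_yv\big\|+C|\xi|/r+\|v\|+C_mr^m .
$$
This proves the second bound in~\eqref{sizes}. The third follows
from~\eqref{Gnorm}.

Finally, $|\Phi-4\phi|\le C|u-\pole||\Phi|+C|v|$. Here we use \eqref{Phiphi} and
the fact that $|u-\pole|\ge c$ on $B_{3\lambda}(\xi)$. The bounded function
$u-\pole$ has norm $\preceq r$ in $L^2(\gamma\,dy)$, hence norm $\preceq r^{1/2}$
in $L^4(\gamma\,dy)$. H\"older's inequality yields~\eqref{compare}.
\end{proof}

If the orders are unbounded, then \eqref{sizes} gives alternative~(ii) of
Theorem~\ref{Thm}. \emph{From now on, $V$ has the maximal order
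$\alpha<\infty$.} We put
$$
  k:=1+\alpha/2,
$$
which is not yet known to be an integer.

\subsection{Reduction to a problem for moments}

Let
$$
  \rho:=r^{\alpha+3/2}, \qquad \Dir:=\|\nabla\Psi\|_{L^2(B_\rho(\xi))}.
$$
By \eqref{sizes} and~\eqref{P}, $\lambda/\rho\preceq r^{1/2}$ and $|P|\le C\rho$
on $B_\rho(\xi)$. This disc is thus much larger than the bubble, while the
background is still negligible on it. In particular,
$|\dot\lambda|+|\dot\xi|\le C\Dir$. Below, $\mathsf e$ denotes any function of
$s$ with $[\mathsf e]\preceq r^{\alpha+1/2}$.

\begin{Proposition}\label{Prop.moments}
For real $p\in\Her_n$, the moment $F_p:=\langle\phi+\sigma,p\rangle$ satisfies
\begin{gather}
  F_p'=-\tfrac n2F_p+\big(1+\tfrac n2\big)p(0)A+\mathsf e, \label{moment}\\
  \big|\langle\Phi,p\rangle-4F_p+4p(0)A\big|\preceq r^{\alpha+1/2}.
  \label{moment2}
\end{gather}
Moreover,
\begin{equation}\label{logmoment}
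\begin{split}
  LA(s)={}&\langle\phi(s),\log|y|\rangle+O(|A(s)|)\\
  &-\int_s^\infty e^{s-\tau}
  \Big(\big\langle\phi,\log|y|+\tfrac12\big\rangle+O(|A|+\Dir)+\mathsf e\Big)
  (\tau)\,d\tau .
\end{split}
\end{equation}
\end{Proposition}
\begin{proof}
The function $f:=\phi+\sigma=w_{\bar z}$ solves $f_t=\Delta\phi+G_{\bar z}$. The
functions $\phi$, $\sigma$ and $G$ vanish for $|y|\le2\eps$, so we may test with
any $\chi(y)$ that is smooth away from the origin:
\begin{equation}\label{weak}
\begin{split}
  \frac{d}{ds}\langle f,\chi\rangle={}&-\langle\phi,H\chi\rangle
  +\int\sigma\,\Big(\chi\gamma+\tfrac12\,y\cdot\nabla_y(\chi\gamma)\Big)dy\\
  &+O\Big(r\int\big(|\dot\xi||f|+|G|\big)\,|\nabla_y(\chi\gamma)|\,dy\Big).
\end{split}
\end{equation}
We use $|\phi|\le C(|\Phi|+|v|)$ and $\int|\sigma|\,dy\le C|A|\preceq r^\alpha$.

Take $\chi=p$. Both $\langle\sigma,p\rangle$ and the second term in~\eqref{weak}
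equal $p(0)A+O(\eps|A|)$. The last term is of type $\mathsf e$, by~\eqref{sizes}.
This proves \eqref{moment} and, with~\eqref{compare}, also~\eqref{moment2}.

Now take $\chi=\log|y|$ and put $Y:=\langle f,\chi\rangle$. Away from the origin,
$H\chi=\frac12$. The second term in~\eqref{weak} is
$\langle\sigma,\chi\rangle+O(|A|)$, and
\begin{equation}\label{Y}
  Y-\langle\phi,\chi\rangle=\langle\sigma,\chi\rangle=-LA+O(|A|).
\end{equation}
For the last term, note that $|\nabla_y(\chi\gamma)|\le C|y|^{-1}e^{-|y|^2/5}$
and $r\,dy/|y|=dx/|x-\xi|$. The contributions of $\sigma$ and of the first term
of~\eqref{G} are $O(|\dot\lambda|+|\dot\xi|)=O(\Dir)$. What remains is at most
$$
  C\int\Big(\frac{\lambda}{d^2}|\Phi|+(1+g)|\Phi|+R\Big)
  e^{-|y|^2/5}\,\frac{dx}{d}.
$$
We estimate the three parts in turn.
\begin{itemize}
\item On $B_\rho(\xi)$ we have $|\Phi|\le|\Psi|+C\rho$. Since
$\int\lambda d^{-3}dx\le C$, the Hardy inequality~\eqref{Hardy} bounds the first
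part there by $C(\Dir+\rho)$. Outside this disc, H\"older's inequality bounds it
by $C_q(\lambda/\rho)(\rho/r)^{-2/q}\|\Phi\|_1$ for any $2\le q<\infty$. Hence
it is of type $\mathsf e$ there.
\item The $L^8(dy)$-norm of $1+g$ over $\{|x|<2\rho_0\}$ is $O(r^{-1/4})$.
H\"older's inequality with exponents $8,8,\frac43$ bounds the second part by
$Cr^{3/4}\|\Phi\|_1$.
\item On $B_\rho(\xi)$ we have $R\le C\rho|\nabla u|+C$, which contributes
$O(\rho)$ by Proposition~\ref{Prop.bubble}(c). Outside, the Schwarz inequality
gives $Cr\sqrt s\,\|R\|$.
\end{itemize}
Altogether,
$$
  Y'=Y-\big\langle\phi,\log|y|+\tfrac12\big\rangle+O(|A|+\Dir)+\mathsf e .
$$
Since $L|A|\le CL\eps/r\le C/r$, we have $e^{-s}Y\to0$. Integrating from infinity
and using~\eqref{Y} gives~\eqref{logmoment}.
\end{proof}

\subsection{Study of the reduced problem}

A hat denotes multiplication by $r^{-\alpha}$. Fix $0<\delta\le1/20$ with
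$8\delta\le|n-\alpha|$ for every integer $n\ne\alpha$. We do not yet know that
$\lambda$ varies regularly, so we work with an envelope in the spirit
of~\cite{Tao}:
\begin{equation}\label{envelope}
  M(s):=\sup_{\tau\ge s_0}e^{-\delta|s-\tau|}|\hat A(\tau)| ,
\end{equation}
where $s_0$ is large and fixed. Since $0<|\hat A|\preceq1$, the supremum is
attained. Also,
\begin{equation}\label{slow}
  M(\tau)\le e^{\delta|\tau-s|}M(s), \qquad M\ge c\,e^{-\delta s}, \qquad
  e^{-s/5}\le Ce^{-\delta s}\min\{M,M^2\}.
\end{equation}
After normalization, the errors $[\mathsf e]$, \eqref{compare}
and~\eqref{moment2} are $O(e^{-s/5})$.

If $\alpha$ is an even integer, $\Her_\alpha$ contains exactly one radial
function $p_*$ with $p_*(0)=1$. It is the Laguerre polynomial of degree $k-1$ in
$|y|^2/4$, and $\|p_*\|=1$. For other $\alpha$ we put $p_*:=0$. In either case,
the elements of $\Her_\alpha$ orthogonal to $p_*$ have zero circular means; in
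particular they vanish at the origin. Set
$$
  X:=\hat F_{p_*}, \qquad N:=\big(M|X|+M^2\big)^{1/2}.
$$
Thus $X\equiv0$ unless $\alpha$ is an even integer, in which case \eqref{moment}
reads
\begin{equation}\label{Xode}
  X'=k\hat A+\hat{\mathsf e}.
\end{equation}
By~\eqref{slow}, it follows in both cases that
\begin{equation}\label{Xslow}
  |X(\tau)-X(s)|\le Ce^{\delta|\tau-s|}M(s), \qquad
  N(\tau)\le Ce^{\delta|\tau-s|}N(s).
\end{equation}

\begin{Proposition}\label{Prop.reduced}
There is a complex-valued $h_*\in\Her_\alpha$ with zero circular means such that
$\Theta:=\hat\Phi-4Xp_*-4h_*$ satisfies
\begin{equation}\label{remainder}
  \|\Theta\|+\big[\|\Theta\|_1\big]+[\hat\Dir]\le CN .
\end{equation}
Moreover,
\begin{equation}\label{matching}
  L\hat A=-\frac{X}{2k}+O(N).
\end{equation}
\end{Proposition}
\begin{proof}
Write $\hat\Phi=\Phi_<+\Phi_=+Z$, according to whether the Hermite degree is less
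than, equal to or greater than $\alpha$.

\emph{The low modes.} For $p\in\Her_n$, \eqref{moment} gives
$$
  \hat F_p'=\tfrac{\alpha-n}{2}\,\hat F_p+\big(1+\tfrac n2\big)p(0)\hat A
  +\hat{\mathsf e}, \qquad |\hat F_p|\preceq1 .
$$
If $n<\alpha$, integration from infinity yields $|\hat F_p|\le CM$. If $n=\alpha$
and $p$ is orthogonal to $p_*$, then $\hat F_p$ converges, with error
$O(e^{-s/5})$. These limits are the coefficients of $h_*$. By~\eqref{moment2},
\begin{equation}\label{low}
  \|\Phi_<\|\le CM, \qquad
  \Phi_==4(X-\hat A)p_*+4h_*+O(e^{-s/5}).
\end{equation}
By~\eqref{slow}, the quantity $E:=\|\Phi_<\|^2+\|\Phi_=\|^2$ therefore equals
$16|X|^2+16\|h_*\|^2+O(N^2)$. Then \eqref{Xslow} gives
\begin{equation}\label{Eslow}
  |E(\tau)-E(s)|\le Ce^{2\delta|\tau-s|}N(s)^2 .
\end{equation}

\emph{The high modes.} By the choice of $\delta$,
$$
  \|\nabla_yZ\|^2-\tfrac\alpha2\|Z\|^2\ge2\delta\|Z\|^2+c\|Z\|_1^2 .
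$$
Fix $s$ and let $\mathcal E(\tau):=\|\hat\Phi(\tau)\|^2-E(s)$. From
\eqref{energy}, \eqref{low} and~\eqref{Eslow} we obtain, for $s_0\le\tau\le s$,
$$
  \mathcal E'+4\delta\,\mathcal E+2c\|Z\|_1^2
  \le Ce^{2\delta(s-\tau)}N(s)^2+Cr\big(\|\hat\Phi\|_1^2+\|\hat R\|^2\big).
$$
The integral of the last term over $[\tau,\tau+1]$ is $O(e^{-\tau/3})$. Multiply
by $e^{-4\delta(s-\tau)}$ and integrate over $[s_0,s]$. Since
$\mathcal E(s)=\|Z(s)\|^2$ and $\mathcal E(s_0)\le C$,
$$
  \|Z(s)\|^2+\int_{s-1}^s\|Z\|_1^2\le CN(s)^2+Ce^{-4\delta s}\le CN(s)^2 .
$$
With \eqref{low} and~\eqref{Xslow}, this proves the bounds on $\Theta$. The disc
$B_\rho(\xi)$ has radius $\rho/r\le r^{1/2}$ in the variable $y$, and
$\Phi_<+\Phi_=$ is a polynomial of bounded degree. So
$$
  \hat\Dir\le C\|Z\|_1+Cr^{1/2}\|\hat\Phi\|+Cr^{3/2},
$$
which completes the proof of~\eqref{remainder}.

\emph{The matching condition.} Let $\chi=1$ or $\chi=\log|y|$. Then
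$\langle h_*,\chi\rangle=0$, and \eqref{compare} and~\eqref{remainder} give
$\langle\hat\phi,\chi\rangle=X\langle p_*,\chi\rangle+O(N)$. After normalization,
the kernel in~\eqref{logmoment} is $e^{k(s-\tau)}$. Using~\eqref{Xslow}, we find
$$
  L\hat A=\frac Xk\Big((k-1)\langle p_*,\log|y|\rangle
  -\tfrac12\langle p_*,1\rangle\Big)+O(N).
$$
If $p_*=0$, this is~\eqref{matching}. Otherwise, pair the distributional identity
$H\log|y|=\frac12-2\pi\delta_0$ with $p_*$. Since $Hp_*=(k-1)p_*$, the expression
in brackets equals $-2\pi\gamma(0)=-\frac12$.
\end{proof}

The next proposition is the only place where the maximality of $\alpha$ is used.

\begin{Proposition}\label{Prop.maximal}
We have $e^{\delta s}M(s)\to\infty$.
\end{Proposition}
\begin{proof}
This function is non-decreasing by~\eqref{slow}. Suppose that it is bounded. Then
$X$ has a limit, approached at the rate $O(e^{-\delta s})$, and $N\to0$. Since
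$L\le Cs+|\log|\hat A||$, we also have $L\hat A\to0$. By~\eqref{matching}, the
limit of $X$ is zero. Hence $|X|+N\le Ce^{-\delta s}=Cr^{2\delta}$, and
\eqref{remainder} gives
\begin{equation}\label{better}
  \|\Phi-4r^\alpha h_*\|+\big[\|\Phi-4r^\alpha h_*\|_1\big]
  \le Cr^{\alpha+2\delta}.
\end{equation}

Furthermore, $\eps\le Cr|A|\le Cr^{\alpha+1+2\delta}$. By~\eqref{sizes},
Proposition~\ref{Prop.outer} applies with $\beta=\alpha+1+2\delta$. The terms
with $n<\alpha+1$ vanish because $V$ has order $\alpha$. So
\begin{equation}\label{better2}
  \|w-r^{\alpha+1}h\|\preceq r^{\alpha+1+2\delta}
  \quad\text{for some } h\in\Her_{\alpha+1}.
\end{equation}
If $\alpha$ is not an integer, then $h=h_*=0$ and $V$ has order
$\alpha+2\delta$, a contradiction.

Let $\alpha$ be an integer, and put
$\bar\partial:=\frac12(\partial_{y_1}+i\partial_{y_2})$. For $p\in\Her_\alpha$,
\eqref{better2} and an integration by parts give
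$$
  \hat F_p=r^{-\alpha-1}\langle\bar\partial w,p\rangle
  \to\langle\bar\partial h,p\rangle .
$$
Since $\bar\partial h\in\Her_\alpha$ and $X\to0$, it follows that
$\bar\partial h=h_*$, which vanishes at the origin. Thus
Proposition~\ref{Prop.Borel} applies to the caloric polynomial
$r^{\alpha+1}h(x/r)$. As $|\xi|\le Cr^2$, the resulting background $V'$ satisfies
$$
  \|\eta(V'-V)-r^{\alpha+1}h\|\le Cr^{\alpha+2}, \qquad
  \|P'-P-4r^\alpha h_*\|_1\le Cr^{\alpha+1}.
$$
By \eqref{better} and~\eqref{better2}, $V'$ has order $\alpha+2\delta$. This
again contradicts maximality.
\end{proof}

\subsection{The asymptotic behaviour of the scale}

\begin{Proposition}\label{Prop.rate}
The number $k$ is an integer, and for some $a_*\in\Com\setminus\{0\}$,
\begin{equation}\label{final}
  a=\big(a_*+o(1)\big)\,e^{-ks}s^{-\frac{2k}{2k-1}}, \qquad
  r^2[\Dir]\le C\lambda\sqrt s .
\end{equation}
\end{Proposition}
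\begin{proof}
We first remove the envelope. Let $\tau=\tau(s)$ attain the supremum
in~\eqref{envelope}. Then $e^{\delta\tau}|\hat A(\tau)|\ge e^{\delta s}M(s)$, so
$\tau\to\infty$ by Proposition~\ref{Prop.maximal}. By~\eqref{slow},
$M(\tau)=|\hat A(\tau)|$. At time $\tau$, \eqref{matching} thus gives
$LM\le C(|X|+M)$, whence
$$
  M(\tau)\le C|X(\tau)|/\tau .
$$
In particular $X\not\equiv0$, so $\alpha$ is even and $k$ is an integer.

Let $|\tau'-\tau|\le1$. By \eqref{Xslow} and~\eqref{matching},
\begin{equation}\label{near}
  X(\tau')=(1+o(1))X(\tau), \qquad
  (L\hat A)(\tau')=(1+o(1))(L\hat A)(\tau).
\end{equation}
On the other hand, \eqref{a} gives
\begin{equation}\label{AL}
  4|\hat A|=(1+o(1))\,r^{-\alpha-1}e^{-L}.
\end{equation}
So $Le^{-L}$ changes by a bounded factor between $\tau$ and $\tau'$, and therefore
$L(\tau')=L(\tau)+O(1)$. Now \eqref{near} yields
$|\hat A(\tau')|=(1+o(1))|\hat A(\tau)|$.

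If $s$ is large and $|s-\tau|>1$, moving $\tau$ one unit towards $s$ would thus
increase the expression in~\eqref{envelope}. Hence $|s-\tau|\le1$. For all large
$s$ we conclude that
$$
  0<M\le C|X|/s, \qquad N\le C|X|/\sqrt s .
$$
Equations \eqref{matching} and~\eqref{Xode} become
\begin{equation}\label{ode}
  \hat A=-\frac{X}{2kL}\big(1+O(s^{-1/2})\big), \qquad
  \frac{X'}{X}=-\frac{1+O(s^{-1/2})}{2L}+\frac{\hat{\mathsf e}}{X}.
\end{equation}
The last term is integrable at infinity by~\eqref{slow}.

Since $L\ge s/2-C$, we first obtain $\log|X|=O(\log s)$. Then \eqref{AL}
and~\eqref{ode} give $2L=(2k-1)s+O(\log s)$. Consequently
$$
  \frac{X'}{X}+\frac1{(2k-1)s}
$$
is integrable, and $s^{1/(2k-1)}X$ has a non-zero complex limit. The first claim
follows from \eqref{ode} and $a=4r^{2k}\hat A$. The second follows from
$[\hat\Dir]\le CN\le C\sqrt s\,|\hat A|$.
\end{proof}

\subsection{The position of the bubble}

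\begin{Proposition}\label{Prop.centre}
We have $\xi/\lambda\to0$.
\end{Proposition}
\begin{proof}
Fix $t$, and let $s$, $r$, $\lambda$, $\xi$ refer to this time. Consider
$t'\in[t,t/e]$. By~\eqref{final}, $\lambda(t')$ is comparable to $\lambda$ and
$|\xi(t')-\xi|\le C\lambda\sqrt s$.

Put $\varrho:=\lambda s^2\ll\rho$ and
$\varphi(x):=(x-\xi)\chi(|x-\xi|/\varrho)$, where $\chi$ is a smooth cut-off equal
to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We claim that
\begin{equation}\label{barycentre}
  \int\varphi\,|\nabla u(t')|^2\,dx=(8\pi+o(1))\,(\xi(t')-\xi)+o(\lambda).
\end{equation}
Indeed, the energy weighted by the cut-off tends to $8\pi$. Its first moment
about $\xi(t')$ over $B_{\Lambda\lambda}(\xi(t'))$ is $o(\lambda)$ for fixed
$\Lambda$, because $|\nabla Q|$ is radial. By Proposition~\ref{Prop.bubble}(c),
the rest of the first moment is $O(\lambda/\Lambda+\varrho^2)$.

The tensor $S_{ij}:=\partial_iu\cdot\partial_ju-\frac12|\nabla u|^2\delta_{ij}$
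satisfies $\sum_i\partial_iS_{ij}=u_t\cdot\partial_ju$ and
$|S|\le C|\nabla u||\Psi|$. By~\eqref{local}, the $t'$-derivative of the integral
in~\eqref{barycentre} is therefore bounded in modulus by
$$
  C\varrho\,\Dir^2+C\varrho^{-1}\|\nabla u\|_{L^2(\mathcal A)}
  \|\Psi\|_{L^2(\mathcal A)}, \qquad
  \mathcal A:=\{\varrho\le|x-\xi|\le2\varrho\}.
$$
Proposition~\ref{Prop.bubble}(c) gives
$\|\nabla u\|_{L^2(\mathcal A)}\le Cs^{-2}$, and \eqref{Hardy} gives
$\|\Psi\|_{L^2(\mathcal A)}\le C\varrho s\Dir$. Also
$[\Dir]\le C[\|\Psi\|_1]\le C$. Using~\eqref{final}, the total change over
$[t,t/e]$ is $O(\varrho r^2+\lambda s^{-1/2})=o(\lambda)$.

Hence $\xi(t/e)-\xi(t)=o(\lambda(t))$. Sum this over the times $te^{-j}$,
$j\ge0$, along which $\lambda$ decreases geometrically.
\end{proof}

Since $\lambda_0/\lambda\to1$, formulas \eqref{a} and~\eqref{final} give
\eqref{rates} with $\kappa=|a_*|$. With Proposition~\ref{Prop.centre} they also
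show that $u(\lambda_0\,\cdot)$ converges to $\Pi\big(a_*/(|a_*|z)\big)$, which
is a rotation of $Q$. Theorem~\ref{Thm} is proved. In Corollary~\ref{Cor}, the
limit is $\kappa$ if $k=1$ and zero in all other cases.

\section{Conclusions}\label{Sec.end}

In self-similar variables, a collapsing bubble acts on $\Psi$ as a small
absorbing hole. By~\eqref{ode}, it shifts the relevant radial eigenvalue of the
oscillator from $k-1$ to approximately $k-1+1/(2L)$. The non-radial modes do not
feel the hole at this order. This is why dropping the symmetry produces neither
new rates of finite order nor any winding of the bubble at such rates.

Two questions remain. The first is whether alternative~(ii) can occur. Our
argument is local, and local solutions of the heat equation can vanish to
infinite order at a given time. We therefore expect that excluding (ii) would
require a global assumption.

The second concerns singular points of mass greater than $8\pi$. If all bubbles
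have the same orientation, $\Psi$ is still bounded (cf.~\cite{SW}), but the
single residue $a$ no longer determines the size of the hole. If both
orientations are present, even the bound on $\Psi$ is lost.

\end{document}
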